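# Cryptography from the exponential hardness of constant-factor lattice approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how small the approximation factor of a worst-case lattice problem can be while its hardness still implies cryptography. Suppose that, for some $\delta>0$, approximating the length of a shortest vector within each constant factor takes time $2^{\delta n}$ in dimension $n$. We prove that one-way functions and collision-resistant hash functions then exist. If the assumption holds against quantum algorithms, public-key encryption exists as well. With a classical reduction, we obtain public-key encryption from exponential hardness at any factor $\omega(\sqrt{\log n})$. The main tool is a version of learning with errors whose noise has a single, exponentially weak, harmonic.

## 1. Introduction

Lattices hold a special place in cryptography, because the security of a randomly chosen key can be deduced from the hardness of a problem in the worst case. This was discovered by Ajtai [4] for one-way functions and by Ajtai and Dwork [5] for public-key encryption. The usual worst-case problem is $\mathrm{GapSVP}_\gamma$. Given a nonsingular integer matrix $B$ of order $n$ and a number $d>0$, one has to distinguish between
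$$\lambda_1(\Lambda)\le d\qquad\text{and}\qquad\lambda_1(\Lambda)>\gamma d,\tag{1.1}$$
where $\Lambda=B\mathbb Z^n$ and $\lambda_1(\Lambda)$ is the length of a shortest nonzero vector. A smaller factor $\gamma$ gives a weaker assumption, and lowering it is a long-standing goal. Constant factors are a natural target, as the problem has long been known to be NP-hard there under randomized reductions [14].

With polynomial-time reductions, Micciancio and Regev [18] reached $\gamma=\widetilde O(n)$ for collision-resistant hashing. For public-key encryption, Regev [20] reached $\widetilde O(n^{3/2})$ by a quantum reduction and Peikert [19] reached $\widetilde O(n^2)$ by a classical one. Aggarwal et al. [1] allowed the reduction to run in time $2^{\varepsilon n}$. Assuming exponential hardness, they obtained $\widetilde O(\sqrt n)$ for hashing and $\widetilde O(n)$ for encryption. A very recent preprint [23] derives public-key encryption from subexponential hardness at the factor $n^{1/2-\varepsilon}$. Our comparison is with that announced statement, and we claim no novelty for polynomial factors.

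In this paper, we remove the dependence of $\gamma$ on the dimension. Our first goal is secret-key cryptography. We show that if one-way functions do not exist, then for one constant $C$ and every large constant $\gamma$, $\mathrm{GapSVP}_\gamma$ can be solved in time $2^{Cn/\gamma}$ for infinitely many $n$. A similar statement holds for collision-resistant hashing. By contrast, the exponents of the known algorithms stay bounded away from zero as the constant $\gamma$ grows.

Our second goal is public-key encryption. The obstacle here is the modulus. A ciphertext is a sum of noisy samples, and the number of terms grows with the logarithm of the modulus. A constant factor therefore calls for a constant modulus, whereas Regev's theorem requires a modulus above $2\sqrt n$. We let the noise wrap around the circle many times and keep only its first harmonic. The iteration of [20] then works with a constant modulus.

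Several ideas come from earlier work. Reading a shift from the first harmonic, so that the rest of the shape is irrelevant, is a familiar device in statistics; see Bercu and Fraysse [9]. Its lattice counterpart is the periodic Gaussian of Aharonov and Regev [3]. Schemes whose dimension is polylogarithmic in the security parameter, with sparse sums of many samples, were built from noisy parities by Yu and Zhang [22] and Brakerski et al. [11]. Running many parameter choices side by side follows Levin [15]. More specific debts are indicated in the proofs.

Section 2 presents the one-way function and the hash function, and Section 3 presents the encryption schemes. The secret-key results are proved in Section 4 and the public-key results in Section 5.

## 2. Secret-key cryptography

Instances of dimension $n$ are taken to have bit length at most $2^{\sqrt n}$, which eventually covers every polynomial bound. For a constant $\gamma\ge1$, let $\delta(\gamma)$ be the infimum of the numbers $\delta$ such that some randomized algorithm solves $\mathrm{GapSVP}_\gamma$ in time $2^{\delta n}$, with error at most $1/3$, for infinitely many $n$. The function $\delta$ is nonincreasing. Our first hypothesis is
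$$\inf_{\gamma\ge1}\delta(\gamma)>0.\tag{$\mathcal H_1$}$$
It holds, in particular, if $\mathrm{GapSVP}_{\gamma(n)}$ requires time $2^{\Omega(n)}$ for some $\gamma(n)$ tending to infinity, however slowly.

Security has its standard meaning. Honest algorithms run in time polynomial in a parameter $\lambda$, and every polynomial-time adversary has advantage $\lambda^{-\omega(1)}$. Put $\ell=\lfloor\log_2\lambda\rfloor$. A *level* is an integer $K$ with $2\le K\le\ell^{1/3}$. At level $K$, set
$$n=K\ell,\qquad\Gamma=\ell^{c_1K},\qquad M=2^{20\ell},$$
where $c_1$ is an absolute constant fixed in Section 4.1. The *small modulus* is the least prime $q\ge K^2$, and the *large modulus* is the least prime $q\ge\Gamma$. For either choice, let
$$w=\lceil K\log_2q\rceil.\tag{2.1}$$
When $\ell$ is large, $q\le2^\ell$ and $w\le\ell$ at every level.

We say that GapSVP is *easy with factor* $\gamma(K,\ell)$ if there are constants $C,K_0$ and an algorithm with the following property. For infinitely many $\ell$ and all levels $K\ge K_0$, it solves $\mathrm{GapSVP}_{\gamma(K,\ell)}$ in dimension $K\ell$ in time $2^{C\ell}$. If the factor depends only on $K$, this implies
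$$\delta(\gamma(K))\le C/K\qquad\text{for all }K\ge K_0.\tag{2.2}$$

For $s\in\mathbb Z_q^n$ and $1\le\alpha\le\sqrt\ell$, define a law $P_s$ on $\mathbb Z_q^n\times\mathbb Z_q$ by
$$P_s(a,b)=q^{-n-1}\Big(1+2\mu\cos\frac{2\pi(b-\langle a,s\rangle)}q\Big),\qquad\mu=\tfrac14e^{-\pi\alpha^2}.\tag{2.3}$$
The *score* of $t\in\mathbb Z_q^n$ on a list of $m$ pairs is
$$S(t)=\frac1m\sum_{i=1}^m\cos\frac{2\pi(b_i-\langle a_i,t\rangle)}q.$$

For the one-way function, take the large modulus and $\alpha=\sqrt\ell$. The function $f_K$ uses its input bits to draw a uniform $s$ and $M$ independent samples of $P_s$. It returns the samples if $S(s)\ge\mu/2$, and the symbol $\bot$ otherwise. Let $F$ apply all the $f_K$ to disjoint parts of its input.

**Theorem 2.1.** *If $F$ is not one-way, then GapSVP is easy with factor $3K$, so that $\delta(\gamma)=O(1/\gamma)$. In particular, $F$ is one-way under $(\mathcal H_1)$.*

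For hashing, take the small modulus. A key at level $K$ consists of independent uniform vectors $a_{j,i}\in\mathbb Z_q^n$, with $j\le w$ and $i\le M$, and
$$h_K(i_1,\dots,i_w)=a_{1,i_1}+\dots+a_{w,i_w}.$$
This maps at least $20n\log_2q$ bits to $\lceil n\log_2q\rceil$ bits. Extend each $h_K$ to inputs of $\lambda$ bits by Merkle–Damgård chaining. Let $H$ return the values of all these extensions at the same input. The output of $H$ has polylogarithmic length, and a collision for $H$ yields a collision for every $h_K$.

**Theorem 2.2.** *If $H$ is not collision resistant, then GapSVP is easy with factor $9Kw=O(K^2\log K)$, so that $\delta(\gamma)=O(\sqrt{\log\gamma/\gamma})$. In particular, $H$ is collision resistant under $(\mathcal H_1)$.*

*Proof.* See Section 4 for both theorems. ∎

**Remark 2.1.** These results do not base cryptography on $\mathrm P\ne\mathrm{NP}$, since NP-hardness does not give $(\mathcal H_1)$. Moreover, for every $\varepsilon>0$, some constant factor admits a coAM protocol running in time $2^{\varepsilon n}$ [1]. This is an obstacle to deducing $(\mathcal H_1)$ from the exponential hardness of satisfiability.

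## 3. Public-key encryption

Fix one of the two moduli and take $\alpha=\sqrt{\ell/w}$ in (2.3). Since $w\le\ell$,
$$\mu^w=4^{-w}e^{-\pi\ell}\ge2^{-7\ell}.\tag{3.1}$$
The scheme at level $K$ is a sparse variant of those in [5, 20].

- **Keys.** The secret key is a uniform $s\in\mathbb Z_q^n$. The public key consists of $w$ blocks of $M$ independent samples of $P_s$.
- **Encryption.** A ciphertext consists of $M$ independently generated pairs. For the bit $0$, each pair is uniform. For the bit $1$, each pair is the sum of $w$ samples, one chosen uniformly from each block.
- **Decryption.** Return $1$ if the score of $s$ on the ciphertext is at least $\mu^w/3$, and $0$ otherwise.

The full scheme has independent keys at all levels. It splits the message bit into uniformly random shares whose exclusive or is the message, and encrypts one share at each level. We call it $\mathcal E_{\rm small}$ or $\mathcal E_{\rm large}$ according to the modulus.

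**Theorem 3.1.** *Both schemes run in polynomial time and, for large $\lambda$, have decryption error at most $2^{-\lambda}$.*

Define $\delta_Q$ like $\delta$, with quantum algorithms, and consider the hypothesis
$$\inf_{\gamma\ge1}\delta_Q(\gamma)>0.\tag{$\mathcal H_2$}$$

**Theorem 3.2.** *If a classical or quantum polynomial-time adversary breaks the semantic security of $\mathcal E_{\rm small}$, then GapSVP is easy for a quantum algorithm with factor $O(K^{3/2}\sqrt{\log K})$. Hence*
$$\delta_Q(\gamma)=O\big(\gamma^{-2/3}(\log\gamma)^{1/3}\big).$$
*In particular, public-key encryption exists under $(\mathcal H_2)$.*

**Theorem 3.3.** *If a classical polynomial-time adversary breaks the semantic security of $\mathcal E_{\rm large}$, then GapSVP is easy for a classical algorithm with factor $O(K^2\sqrt{\log\ell})$. In particular, public-key encryption exists if $\mathrm{GapSVP}_{\gamma(n)}$ requires classical time $2^{\Omega(n)}$ for some $\gamma(n)=\omega(\sqrt{\log n})$.*

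*Proof.* See Section 5 for the three theorems. ∎

**Remark 3.1.** We do not know whether the classical hypothesis $(\mathcal H_1)$ alone gives public-key encryption. In addition, our schemes are far from practical and we claim only superpolynomial security. Those of [1] are exponentially secure under their stronger assumptions.

## 4. Proofs of the secret-key results

### 4.1. Conventions and known facts

A successful adversary has, for some constant $c$ and infinitely many $\ell$, running time at most $2^{c\ell}$ and advantage at least $2^{-c\ell}$ at some $\lambda\in[2^\ell,2^{\ell+1})$. The solvers and collision finders below guess this $\lambda$, which costs a factor $2^{-\ell}$ in their success probability.

We fix such an $\ell$, assumed large, and a level $K\ge K_0$. Constants in $O(\cdot)$ may depend on $c$ but never on $K$. We call a quantity *small* if it is at most $2^{O(\ell)-c_0n}$ for an absolute constant $c_0>0$. Since $n=K\ell$, choosing $K_0$ last makes every small quantity less than any required bound $2^{-O(\ell)}$.

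Real numbers and elementary random draws are handled with $2^{O(\ell)}$ bits of precision. The resulting errors are small and are omitted. Every procedure is stopped at its stated time bound, even when its promise fails.

Write $\chi(t)=e^{2\pi it}$, $\rho_\sigma(x)=e^{-\pi\|x\|^2/\sigma^2}$ and $\rho_\sigma(A)=\sum_{x\in A}\rho_\sigma(x)$. Let $D_{A,\sigma}$ be the law on $A$ proportional to $\rho_\sigma$. Let $L$ be the dual lattice of $\Lambda$, and put $\lambda_1=\lambda_1(\Lambda)$. Distances between laws are in total variation. By Poisson summation, if $v$ has law $D_{L,r}$, then
$$\mathbb E\,\chi(\langle v,z\rangle)=\rho_{1/r}(\Lambda+z)/\rho_{1/r}(\Lambda).\tag{4.1}$$

Banaszczyk's inequality ([8]; see [18], Lemma 2.10) implies that the points of any coset $\Lambda+x$ with norm above $\sigma\sqrt n$ have total $\rho_\sigma$-mass at most $2\cdot5^{-n}\rho_\sigma(\Lambda)$. It follows that
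$$\rho_\sigma(\Lambda\setminus\{0\})\le3\cdot5^{-n}\qquad\text{if }\lambda_1>\sigma\sqrt n,\tag{4.2}$$
$$0\le\rho_\sigma(\Lambda+x)-\rho_\sigma(x)\le3\cdot5^{-n}\qquad\text{if }\lambda_1\ge3\sigma\sqrt n,\ \|x\|\le\sigma\sqrt n.\tag{4.3}$$

Block reduction [21], with the algorithm of [6] in blocks of size $\ell$, approximates a shortest vector within $\ell^{O(K)}$ in time $2^{O(\ell)}$. Applied to successive projections of $L$, it gives a basis whose Gram–Schmidt norms are at most $\ell^{O(K)}\lambda_n(L)$. Here $\lambda_n$ is the last successive minimum, and $\lambda_n(L)\le n/\lambda_1$ by [8]. Lemma 2.3 of [10] samples $D_{L,r}$ in polynomial time whenever $r$ exceeds these norms by a factor $\sqrt{\ln(2n+4)/\pi}$. We can therefore fix $c_1$ so that
$$D_{L,r}\text{ can be sampled in time }2^{O(\ell)}\text{ whenever }r\ge\Gamma/\lambda_1.\tag{4.4}$$

Finally, under $P_s$, the vector $a$ is uniform and independent of $b-\langle a,s\rangle$. Thus $S(t)$ has mean $\mu$ if $t=s$, and mean $0$ otherwise. By Hoeffding's inequality,
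$$\mathbb P\big(\exists t:\ |S(t)-\mu\mathbf 1_{t=s}|\ge\mu/4\big)\le2q^ne^{-m\mu^2/32}.\tag{4.5}$$

### 4.2. Two lemmas on decoding

A *$\beta$-decoder* takes $(B,R,y)$ and runs in time $2^{O(\ell)}$. Whenever $y\in\Lambda+x$ with $\|x\|\le R\le\lambda_1/\beta$, it returns $\widehat x$ such that $\|\widehat x-x\|<R/(4\sqrt K)$, except with small probability. The first lemma is a form of the Goldreich–Goldwasser argument [13], as used in [19, 16] and, beyond polynomial time, in [1].

**Lemma 4.1.** *A $\beta$-decoder yields an algorithm for $\mathrm{GapSVP}_{\beta\sqrt K}$ running in time $2^{O(\ell)}$.*

*Proof.* Given $(B,d)$, put $R=d\sqrt K$ and $\tau=d/\sqrt\ell=R/\sqrt n$. Draw $x$ from $p=D_{\frac12\mathbb Z^n,\tau}$, coordinate by coordinate. Give the decoder the representative $y$ of $x$ in the fundamental parallelepiped of $B$. Call the trial a *miss* if $\|\widehat x-x\|\ge d/4$. Run $2^{3\ell}$ independent trials, and declare $\lambda_1\le d$ if one of them misses.

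If $\lambda_1>\beta\sqrt K\,d$, the decoder's promise holds unless $\|x\|>\tau\sqrt n$. This event has probability at most $2\cdot5^{-n}$. So the probability of any miss is small.

If $\lambda_1\le d$, some multiple $u$ of a shortest vector satisfies $d/2<\|u\|\le d$. As $u/2\in\frac12\mathbb Z^n$, completing the square gives
$$\sum_x\sqrt{p(x)p(x+u)}=e^{-\pi\|u\|^2/(4\tau^2)}\ge e^{-\pi\ell/4}.$$
By the Cauchy–Schwarz inequality, $\sum_x\min(p(x),p(x+u))\ge\frac12e^{-\pi\ell/2}$. The points $x$ and $x+u$ give the same input $y$, and no answer is at distance less than $d/4$ from both. Their conditional miss probabilities therefore sum to at least $1$. Hence a trial misses with probability at least $\frac14e^{-\pi\ell/2}\ge2\cdot2^{-3\ell}$, and some trial misses with probability at least $1-e^{-2}$. ∎

A *solver* for $(q,\alpha)$ is an algorithm such that, for some $m=2^{O(\ell)}$, given $m$ samples of $P_s$ with $s$ uniform, it returns $s$ with probability at least $1/m$ in time $2^{O(\ell)}$. The next lemma adapts the classical part of Regev's reduction [20].

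**Lemma 4.2.** *Suppose that a solver for $(q,\alpha)$ exists and that $\lambda_1\ge3\sigma\sqrt n$. Let $T\ge1$. Given $T2^{O(\ell)}$ independent samples of $D_{L,q/\sigma}$, one can find the lattice point closest to any fixed $y$ with $\operatorname{dist}(y,\Lambda)\le\alpha\sigma$, with failure probability at most $2^{-T}$. The time is $2^{O(\ell)}$ times a polynomial in $T$ and the length of $y$.*

*Proof.* Write $y=Bs+x$ with $s\in\mathbb Z^n$ and $\|x\|\le\alpha\sigma$. Set $\nu=\rho_\sigma(x)$, so that $4\mu\le\nu\le1$. From a sample $v$, form
$$a=B^{\mathsf T}v\bmod q,\qquad\varphi=\langle v,y\rangle/q.$$
For a parameter $\kappa\in[0,1]$, draw $b\in\mathbb Z_q$ with probability $q^{-1}(1+\kappa\cos2\pi(b/q-\varphi))$.

Fourier inversion on $\mathbb Z_q^n$ and (4.1) give, for $j\in\{0,1\}$,
$$q^n\,\mathbb E\big[\chi(j\varphi)\mathbf 1_{a=a_0}\big]=\frac1{\rho_\sigma(q\Lambda)}\sum_{k\in\mathbb Z^n}\chi(-\langle k,a_0\rangle/q)\,\rho_\sigma(Bk+jy).\tag{4.6}$$
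Isolate the term $k=-js$. By (4.2) and (4.3), the right side is within $6\cdot5^{-n}$ of $1$ when $j=0$, and of $\nu\chi(\langle s,a_0\rangle/q)$ when $j=1$. Consequently,
$$\Big|q^{n+1}\mathbb P(a=a_0,b=b_0)-1-\kappa\nu\cos\frac{2\pi(b_0-\langle a_0,s\rangle)}q\Big|\le4^{-n}.\tag{4.7}$$

The unknown error $x$ now matters only through the scalar $\nu$. Choose $\kappa$ uniformly among the multiples of $1/(4m^2)$ in $(0,1]$. With probability at least $1/(4m^2)$, we have $|\kappa\nu-2\mu|\le1/(4m^2)$. In that case, by (4.7), a batch of $m$ pairs is within $1/(2m)$ of $m$ samples of $P_s$.

Choose a uniform $s_0\in\mathbb Z_q^n$, add $\langle a,s_0\rangle$ to each $b$, run the solver, and subtract $s_0$ from its answer. This returns $s\bmod q$ with probability at least $1/(8m^3)$. After $T2^{O(\ell)}$ repetitions, the list of answers contains $s\bmod q$, except with probability $2^{-T}/(2n)$.

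Next, compute scores on $T2^{O(\ell)}$ fresh pairs made with $\kappa=1$. By (4.7), the correct answer has mean score at least $2\mu-4^{-n}$, and every other answer has mean score at most $4^{-n}$. Since $\mu\ge2^{-5\ell}$, Hoeffding's inequality shows that the correct answer has the highest score, except with probability $2^{-T}/(2n)$.

Let $\bar s$ be an integer representative of $s\bmod q$. Replacing $y$ by $(y-B\bar s)/q$ divides the error by $q$. After $n$ rounds, the distance to $\Lambda$ is at most $3^{-n}\lambda_1$. Babai's algorithm [7], whose approximation factor is $2^{n/2}$, then finds the closest point. Undoing the rounds gives $Bs$. ∎

Suppose now that $q$ is the large modulus. Given $R\le\alpha\lambda_1/(3\sqrt n)$, put $\sigma=R/\alpha$. Then $\lambda_1\ge3\sigma\sqrt n$ and $q/\sigma\ge\Gamma/\lambda_1$, so (4.4) supplies the samples for Lemma 4.2. Taking $T=n$, we conclude that
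$$\text{a solver for the large modulus yields a }(3\sqrt n/\alpha)\text{-decoder.}\tag{4.8}$$

### 4.3. Proof of Theorem 2.1

Suppose that an adversary inverts $F$. Given $M$ samples of $P_s$, use them as the output of $f_K$, generate the other components honestly, and run the adversary.

We have $M\mu^2\ge2^{10\ell}$. By (4.5), except with small probability, $s$ is the only vector with score at least $\mu/2$. On that event, the samples are indeed the output of $f_K$, and each of their preimages encodes $s$. We thus obtain a solver at every level $K\ge K_0$, with constants independent of $K$.

As $\alpha=\sqrt\ell$, (4.8) gives a $3\sqrt K$-decoder, and Lemma 4.1 gives the factor $3K$. The bound on $\delta$ follows from (2.2) and monotonicity. ∎

### 4.4. Proof of Theorem 2.2

Here $q$ is the small modulus. An adversary against $H$ finds a collision for $h_K$ with probability $\varepsilon\ge2^{-O(\ell)}$. We use it to narrow Gaussian samples repeatedly, and then decode from the narrow samples. The first step uses the rerandomization idea of Brakerski, Stephens-Davidowitz and Vaikuntanathan [12].

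**Lemma 4.3.** *Let $g_1,\dots,g_N$ be independent and uniform in $\mathbb Z_q^n$, with $2^{20\ell}\le N\le2^{21\ell}$. In time $2^{O(\ell)}$, except with small probability, one can find at least $N/(64w^5)$ relations $\sum_{i\in I}\pm g_i=0$. Their index sets are disjoint and have a common size $k$ with $2\le k\le2w^2$.*

*Proof.* Form $w$ blocks of $N'=\lfloor N/w\rfloor\ge2^{19\ell}$ indices. Omit one block, and let $p$ be the law of the sum of one random element from each remaining block. Two different choices of indices have equal sums with probability $q^{-n}$ over the $g_i$. Hence, by (2.1),
$$\mathbb E\sum_a\big(q^np(a)-1\big)^2\le q^{2n}(N')^{-(w-1)}\le q^{-7n}.$$
By Markov's inequality, except with small probability, $|q^np(a)-1|\le2^{-n}$ for all $a$ and every omitted block. Fix such a list.

A *full sum* is the sum of one random element from each of the $w$ blocks. Its law satisfies the same bound. By Bayes' formula, conditionally on its value, it uses any given index with probability at most $2/N'$.

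Let $U$ be the set of indices already used, and suppose that $|U|\le N'/(16w)$. Build a key for $h_K$ from $wM$ independent full sums. Its distance from a uniform key is small, so the adversary finds a collision with probability at least $\varepsilon/2$. A collision is a signed relation among $2t$ distinct key entries, where $1\le t\le w$.

Conditionally on the key and the collision, the decompositions of these entries are independent. The probability that they meet $U$ or one another is therefore at most
$$4w(|U|+2w^2)/N'\le1/2.$$
Otherwise, they expand into a new relation of size $2tw$.

Each attempt thus succeeds with probability at least $\varepsilon/4$, given the past. Allow $\lceil4n/\varepsilon\rceil$ attempts per relation, and continue until $|U|>N'/(16w)$. Except with small probability, this produces at least $N/(64w^4)$ relations. Keep those of the most frequent size. ∎

The second step is the convolution theorem of Micciancio and Peikert [17], used in a similar way in [2]. We include the proof because the size of the error matters.

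**Lemma 4.4.** *Let $\lambda_1\ge3\sigma\sqrt n$, $p\in\{1,q\}$ and $r\ge p/\sigma$. Let $A_1,\dots,A_k$ be cosets of $pL$ whose sum is $pL$. If the $v_i$ are independent with laws $D_{A_i,r}$, then $(v_1+\dots+v_k)/p$ is within $k4^{-n}$ of $D_{L,r\sqrt k/p}$.*

*Proof.* Let $A,A'$ be cosets of $pL$ and let $r_1\ge r$. Put $r_2^2=r_1^2+r^2$ and $r_3=r_1r/r_2\ge r/\sqrt2$. The convolution of $D_{A,r_1}$ and $D_{A',r}$ gives $z\in A+A'$ a mass proportional to
$$\rho_{r_2}(z)\,\rho_{r_3}\big(A'-(r/r_2)^2z\big).$$
By Poisson summation, the second factor is independent of $z$ up to a relative error $\rho_{p/r_3}(\Lambda\setminus\{0\})$. Since $p/r_3\le\sqrt2\,\sigma$, this error is at most $3\cdot5^{-n}$ by (4.2). The convolution is therefore within $4^{-n}$ of $D_{A+A',r_2}$. Induction on $k$ finishes the proof. ∎

We now build a $9w\sqrt K$-decoder. Given $R$, put $\sigma=3wR/\sqrt\ell$. The promise then says that $\lambda_1\ge3\sigma\sqrt n$.

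Consider $N$ samples $v_i$ of $D_{L,r}$ with $r\ge q/\sigma$. By (4.6) with $j=0$ and $q/r$ in place of $\sigma$, each $g_i=B^{\mathsf T}v_i\bmod q$ is within $4^{-n}$ of uniform. Apply Lemma 4.3 and, for each relation, output $q^{-1}\sum_{i\in I}\pm v_i$.

The relations depend on the $v_i$ only through their cosets modulo $qL$. Conditionally on these cosets and on the relations, the $v_i$ are independent Gaussians on their cosets. By Lemma 4.4 and disjointness, the outputs are, up to a small error, independent samples of $D_{L,r\sqrt k/q}$. Call this operation a *round*. For $K\ge K_0$, we have $\sqrt k/q\le\sqrt2\,w/q\le1/2$.

Start from $2^{21\ell}$ samples of width $\Gamma q/\sigma$, obtained from (4.4). Perform rounds while the width is at least $q/\sigma$. After at most $\log_2\Gamma+1$ rounds, the width lies in $[1/\sigma,q/\sigma)$.

Adding samples in groups of four doubles the width, by Lemma 4.4 with $p=1$. Do so until the width lies in $[q/\sigma,2q/\sigma)$, and then perform one last round. The final width satisfies
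$$1/\sigma\le r\le3w/\sigma.$$
In total, the list shrinks by a factor $2^{O(K\log K\log\ell)}\le2^\ell$. It therefore always has at least $2^{20\ell}$ elements, as Lemma 4.3 requires, and the accumulated error is small.

Let $y\in\Lambda+x$ with $\|x\|\le R$, so that $r\|x\|\le\sqrt\ell$. Denote the coordinate vectors by $e_i$. Let $G_i^\pm$ be the average of $\cos2\pi\langle v,y\pm e_i/r\rangle$ over the final list. By (4.1)–(4.3) and Hoeffding's inequality, except with small probability,
$$\big|G_i^\pm-e^{-\pi\|rx\pm e_i\|^2}\big|\le2^{-8\ell}\qquad\text{for all }i.$$
These exponentials are at least $e^{-\pi(\sqrt\ell+1)^2}\ge2^{-5\ell}$. Consequently,
$$\widehat x_i=\frac1{4\pi r}\ln\frac{G_i^-}{G_i^+}$$
satisfies $|\widehat x_i-x_i|\le2^{-2\ell}/r$. Hence $\|\widehat x-x\|\le\sqrt n\,2^{-2\ell}\sigma<R/(4\sqrt K)$. Lemma 4.1 gives the factor $9Kw$, and (2.2) gives the bound on $\delta$. ∎

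## 5. Proofs of the public-key results

### 5.1. Proof of Theorem 3.1

All the algorithms run in time $2^{O(\ell)}$. At a given level, let $z_j$ be the average of $\chi((b-\langle a,s\rangle)/q)$ over block $j$. Its mean is $\mu$. By Hoeffding's inequality and (3.1),
$$\mathbb P\big(|z_j-\mu|>\mu/(4w)\big)\le4e^{-M\mu^2/(64w^2)}\le4e^{-2^{4\ell}/64}.$$
Outside these events,
$$|z_1\cdots z_w-\mu^w|\le(e^{1/4}-1)\mu^w<\mu^w/3.$$
Given the keys, the score of an encryption of $1$ then has mean $\operatorname{Re}(z_1\cdots z_w)\ge2\mu^w/3$. The score of an encryption of $0$ has mean $0$. In both cases, decryption fails with probability at most $e^{-M\mu^{2w}/18}\le e^{-2^{6\ell}/18}$. A union bound over blocks and levels concludes the proof. ∎

### 5.2. From an adversary to a solver

The conventions of Section 4.1 are again in force. The last part of the next proof is the search-to-decision argument of [20].

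**Lemma 5.1.** *An adversary against either scheme yields a solver for $(q,\sqrt{\ell/w})$ at every level $K\ge K_0$.*

*Proof.* Suppose that the adversary guesses a uniform encrypted bit with probability at least $1/2+\varepsilon$, where $\varepsilon=2^{-c\ell}$. By generating the keys and shares of the other levels ourselves, we obtain the same advantage against level $K$ alone.

Define a test on $wM$ pairs as follows. Use the pairs as a public key, encrypt a uniform bit, and accept if the adversary guesses it. On samples of $P_s$ with $s$ uniform, the test accepts with probability at least $1/2+\varepsilon$.

Now let the pairs be uniform. Two different choices of one index per block have equal sums with probability $q^{-n-1}$. By the Cauchy–Schwarz inequality, the law of a random sum, given the key, has expected distance at most
$$\tfrac12\big(q^{n+1}M^{-w}\big)^{1/2}\le2^{-n}$$
from uniform. So the test accepts with probability at most $1/2+M2^{-n}\le1/2+\varepsilon/2$.

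To decide whether $s_i=g$, replace each sample $(a,b)$ by $(a+te_i,b+tg)$, with a fresh uniform $t\in\mathbb Z_q$. If $g=s_i$, the law remains $P_s$. Otherwise it becomes uniform, because $q$ is prime.

In each batch of $wM$ pairs, also add $\langle a,s_0\rangle$ to $b$ for a fresh uniform $s_0$. This makes the secret uniform and preserves the uniform law. Running the test on $O(n/\varepsilon^2)$ batches separates the two cases with error at most $2^{-n}$. Trying all $nq\le2^{O(\ell)}$ choices of $(i,g)$ recovers $s$. ∎

### 5.3. Proof of Theorem 3.2

We use Lemma 3.14 of Regev [20]. Given $d'<\lambda_1/2$ and an oracle returning the closest point of $\Lambda$ to any target within distance $d'$, a polynomial-time quantum algorithm outputs a sample within $2^{-\Omega(n)}$ of $D_{L,\sqrt n/(\sqrt2d')}$.

Lemma 5.1 provides a solver with $\alpha=\sqrt{\ell/w}$. As $q\ge K^2$ and $w=O(K\log K)$, we have $q^2\ge2Kw$ for $K\ge K_0$. Equivalently,
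$$\alpha q\ge\sqrt{2n}.\tag{5.1}$$
Given $R\le\alpha\lambda_1/(3\sqrt n)$, put $\sigma_j=2^{-j}R/\alpha$ for $0\le j\le n$. Each $\sigma_j$ satisfies the hypothesis of Lemma 4.2. For $j=n,\dots,0$, we shall produce a list of $N=2^{O(\ell)}$ samples of $D_{L,q/\sigma_j}$, with the same $N$ at every stage. The first list comes from (4.4), because $2^n\ge\Gamma$.

Suppose that we hold an exactly distributed list at stage $j\ge1$. Take $d'=\sqrt{2n}\,\sigma_j/q$. By (5.1), $d'\le\alpha\sigma_j<\lambda_1/2$. Let $T_0=2^{O(\ell)}$ bound the bit length of the oracle queries in Regev's algorithm at all stages. Apply Lemma 4.2 with $T=T_0+2n+1$, and let $N$ be the number of samples it needs.

By Markov's inequality and a union bound over the queries, the list has the following property with probability at least $1-2^{-n}$. For every query within distance $d'$ of $\Lambda$, the algorithm of Lemma 4.2, run on this fixed list, fails with probability at most $2^{-n}$.

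Fix such a list. It can be reused in all the oracle calls. Running the algorithm coherently, copying its answer and uncomputing implements each call with error $O(2^{-n/2})$. Hence $N$ independent runs of Regev's algorithm give, up to a small error, $N$ independent samples of width
$$\frac{\sqrt n}{\sqrt2\,d'}=\frac q{2\sigma_j}=\frac q{\sigma_{j-1}}.$$

Times and errors add over the $n$ stages, so the total time is $2^{O(\ell)}$ and the total error is small. With the last list, Lemma 4.2 decodes up to distance $\alpha\sigma_0=R$. We have built a quantum $\beta$-decoder with $\beta=3\sqrt n/\alpha=3\sqrt{Kw}$. Lemma 4.1 gives the factor
$$3K\sqrt w=O\big(K^{3/2}\sqrt{\log K}\big),$$
and the quantum form of (2.2) gives the bound on $\delta_Q$. ∎

### 5.4. Proof of Theorem 3.3

For the large modulus, $w=O(K^2\log\ell)$. Lemma 5.1, (4.8) and Lemma 4.1 show classically that GapSVP is easy with factor $3K\sqrt w=O(K^2\sqrt{\log\ell})$.

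Let $\gamma(n)=\omega(\sqrt{\log n})$. For each fixed $K\ge K_0$, the factor above is at most $\gamma(K\ell)$ once $\ell$ is large. Thus $\mathrm{GapSVP}_{\gamma(n)}$ is solved in time $2^{Cn/K}$ for infinitely many $n$. Since $C$ does not depend on $K$, this contradicts hardness $2^{\Omega(n)}$. ∎
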